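\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic stability of accelerating kinks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Under a constant force the $\phi^4$ model on the line has an exact solution in which a kink and an antikink accelerate away from each other. We prove that it is asymptotically stable, uniformly in space and without symmetry, for every nonzero force that leaves two vacua. For small forces we also treat a single kink. The wake of the kinks is a long range wave that need not be small. We show that it decays at the sharp rate, with a logarithmic phase correction.
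\end{abstract}

\section{Introduction}
We study the long time behavior of kinks driven by a constant force,
\begin{equation}\label{phi4}
\Box\varphi+\varphi^3-\varphi=h,\qquad 0<h<2/(3\sqrt3),
\end{equation}
where $\Box=\pa_t^2-\pa_x^2$. For these $h$ there are two stable vacua of different energy, and a kink between them is pushed into the higher one. More generally we consider
\begin{equation}\label{eq}
\Box\phi+U'(\phi)=0 .
\end{equation}

The picture of a driven kink as a particle is an old one in condensed matter physics \cite{FTBK}. The same problem describes the growth of a bubble of true vacuum \cite{C}. The particle picture, and its analogue for interfaces, have been justified on finite time intervals \cite{St,GJ}. For all times, stability has been studied in the approximation where the wall is infinitely thin \cite{GV,W}. We know of no proof for the field equation \eqref{phi4} that is valid for all times. When $h=0$ the kink has both an internal mode and a threshold resonance. Odd perturbations are treated in \cite{KMM,DM}. General perturbations are treated in \cite{KMMV,CLY} for models with no threshold resonance, and in \cite{CL} for the sine-Gordon equation.

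Following Coleman \cite{C}, put $r=(x^2-t^2)/4$. Then $\Phi(r)$ solves \eqref{eq} if
\begin{equation}\label{ode}
(r\Phi')'=U'(\Phi).
\end{equation}
For $r>0$ the left side is the radial Laplacian of $\R^2$ at radius $2\sqrt r$. We assume:
\begin{itemize}
\item[(H1)] $U$ is smooth, $U(0)=U'(0)=0<U''(0)$, and \eqref{ode} has a smooth solution $\Phi\not\equiv0$ on $\R$ with $\Phi(r)\to0$ as $r\to+\infty$.
\item[(H2)] The operator $L=-\pa_r r\pa_r+U''(\Phi)$ on $r>0$, that is $-\Delta+U''(\Phi)$ on radial functions in the plane, has trivial kernel and exactly one negative eigenvalue.
\item[(H3)] $\Phi(r)\to\phi_*$ as $r\to-\infty$, where $U'(\phi_*)=0$ and $U''(\phi_*)=1$.
\end{itemize}
The value $1$ is a choice of units. After a translation of $\varphi$ and a change of units, \eqref{phi4} satisfies (H1)--(H3) for every $h$ in the stated range, see Lemma \ref{check}. The solution $\Phi$ consists of two walls, a kink and an antikink, which move along hyperbolas.

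Between the walls there is a wake. Write $t=\rho\cosh y$, $x=\rho\sinh y$ and
\[
\alpha=-\tfrac12U'''(\phi_*),\qquad \beta=-\tfrac16U''''(\phi_*),\qquad
\kappa=-\tfrac38\beta-\tfrac5{12}\alpha^2 .
\]
Delort \cite{D} showed that small localized perturbations of a vacuum decay like $\rho^{-1/2}$, with a phase correction of order $\log\rho$; see also Lindblad and Soffer \cite{LS}. We shall see that $\Phi$ has an expansion of the same kind,
\begin{equation}\label{asym}
\phi=\phi_*+\rho^{-1/2}\operatorname{Re}\big(a(y)\,e^{i\rho+i\kappa|a(y)|^2\log\rho}\big)+O(\rho^{-1}),\qquad\rho\ge1,
\end{equation}
with a constant amplitude $a(y)=a_0$. This wave is not localized in $y$, and it need not be small.

\begin{theorem}\label{T1}
Assume {\rm(H1)--(H3)}. There is an integer $m$ such that for each $R\ge2$ there are $\ve_0,C>0$ with the following property. Let $f_0,f_1$ be smooth and supported in $[-R,R]$, with $\ve=\|f_0\|_{C^m}+\|f_1\|_{C^m}\le\ve_0$. Then the solution of \eqref{eq} with
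\[
\phi(0,x)=\Phi(x^2/4)+f_0(x),\qquad\pa_t\phi(0,x)=f_1(x)
\]
exists for all $t\ge0$. There is a point with $|t_0|+|x_0|\le C\ve$ such that $\widetilde\Phi=\Phi\big(((x-x_0)^2-(t-t_0)^2)/4\big)$ satisfies
\[
\sup_{t\ge0,\,x\in\R}|\phi-\widetilde\Phi|\le C\ve,\qquad
\lim_{t\to\infty}\,\sup_{x\in\R}|\phi-\widetilde\Phi|=0 .
\]
In hyperbolic coordinates centered at $(t_0,x_0)$, \eqref{asym} holds uniformly in $y\in\R$, with $a$ continuous and $\big||a(y)|^2-|a_0|^2\big|\le C\ve$.
\end{theorem}

To obtain a single kink we remove the left wall. Fix a smooth $\chi$ with $\chi=1$ for $x\ge-1$ and $\chi=0$ for $x\le-2$, and set
\[
\mathcal K(x)=\phi_*+\chi(x)\big(\Phi(x^2/4)-\phi_*\big).
\]

\begin{theorem}\label{T2}
Let $U$ be the normalized potential of \eqref{phi4}. There are $h_0>0$ and $m$ such that for $0<h<h_0$ and $R\ge2$ there are $\ve_0,C>0$ with the following property. Let $f_0,f_1$ be as in Theorem \ref{T1}, but supported in $[-2,R]$, and let $\phi$ have data $(\mathcal K+f_0,f_1)$. Then there is a point with $|t_0-x_0|\le C\ve$ such that
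\[
\sup_{x\ge0}|\phi-\widetilde\Phi|+\sup_{x\le0}|\phi-\phi_*|\to0\quad\text{as }t\to\infty .
\]
In hyperbolic coordinates centered at $(t_0,x_0)$, \eqref{asym} holds uniformly in $y$, with $a$ continuous and bounded.
\end{theorem}

\begin{remark}
No parity condition or Fermi golden rule is used. However, $\ve_0$ depends on $h$, so the theorems do not settle the case $h=0$. We also do not give a rate of convergence at the walls.
\end{remark}

We use the null coordinates $x^\pm=(t\pm x)/2$, in which $\Box=\pa_+\pa_-$ and $r=-x^+x^-$. Inside the light cone we set $V=\rho^{1/2}(\phi-\phi_*)$ and denote $\pa_\rho$ by a dot. Then \eqref{eq} becomes
\begin{equation}\label{V}
\ddot V+V-\rho^{-2}\pa_y^2V=\cF(\rho,V):=\alpha\rho^{-1/2}V^2+\beta\rho^{-1}V^3+\rho^{-3/2}\gamma(\rho,V).
\end{equation}
Here $\gamma$ and its $V$-derivatives are bounded for bounded $V$ and $\rho\ge1$.

The proof has two parts. In the wake we treat \eqref{V} as an ODE on each ray and bound $\pa_y^2V$ by energy estimates, as in \cite{LS}. Since $V$ is not small, the energies may grow like a large power of $\rho$. This power is almost independent of the number of derivatives, so interpolation recovers slow growth for the low derivatives. A device of this kind is used at cosmological singularities in \cite{RS}. For large long range waves in the Schr\"odinger equation see \cite{BV,CN}. At a wall we use the fact that radiation eventually falls behind the light ray to which the wall is asymptotic. The flux through this ray controls the perturbation of the wall, and also gives the boundary data for the wake.

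We modify $U$ outside a neighborhood of the range of $\Phi$ so that $U''$ and all its derivatives are bounded. Smooth data then give smooth solutions on $\R^2$, which depend Lipschitz continuously on the data in $C^m$ on compact sets. Our estimates show that the modification is not seen for $t\ge0$. Throughout, $\delta=1/40$.

\section{The equation along a ray}
In this section $V=V(\rho)$ and $Z=V-i\dot V$. We consider
\begin{equation}\label{ray}
\ddot V+V=\cF(\rho,V)+F .
\end{equation}

\begin{lemma}\label{Lode}
Let $A\ge0$ and let $\rho_0$ be large, depending on $A$ and $U$. Suppose that $V$ solves \eqref{ray} on $[\rho_0,\rho_1)$, with $|Z|\le A+1$ and $|F|\le\lambda\rho^{-7/4}$, $\lambda\le1$. Then the following hold, with constants depending on $A$ and $U$.

{\rm(a)} $|Z(\rho)|\le|Z(\rho_0)|+\frac14+C\lambda$.

{\rm(b)} If $\widetilde V,\widetilde F$ satisfy the same assumptions and $|F-\widetilde F|\le\lambda'\rho^{-7/4}$, then
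\begin{equation}\label{diff}
\rho^{-\delta}|Z-\widetilde Z|\le C\big(|Z(\rho_0)-\widetilde Z(\rho_0)|+\lambda'\big).
\end{equation}

{\rm(c)} If $\rho_1=\infty$, then $Z=ae^{i\rho+i\kappa|a|^2\log\rho}+O(\rho^{-1/2})$ for some $a\in\mathbb C$. In the situation of {\rm(b)}, $\big||a|^2-|\widetilde a|^2\big|$ is bounded by the right side of \eqref{diff}.
\end{lemma}
\begin{proof}
We have $\dot Z=iZ-i\cF-iF$ and $V=(Z+\overline Z)/2$. Put
\[
\zeta=Z+\rho^{-1/2}P_2+\rho^{-1}P_3,\qquad P_2=\tfrac{\alpha}{12}\big(3Z^2-6|Z|^2-\overline Z^2\big).
\]
This removes the quadratic terms. The cubic terms of $\dot\zeta-i\zeta$ that do not come from $P_3$ are $-i\rho^{-1}\big(\beta V^3+\alpha^2V^2(Z-\overline Z/3)\big)$. A cubic polynomial $P_3$ removes all of them except the multiple of $|Z|^2Z$. With $I=|\zeta|^2$ we get
\begin{equation}\label{zeta}
\dot\zeta=i(1+\kappa I/\rho)\zeta+\rho^{-3/2}S_1(\rho,Z)+S_2(\rho,Z)F,
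\end{equation}
where $S_1,S_2$ are bounded and Lipschitz in $Z$, uniformly in $\rho$. For large $\rho_0$ the map $Z\mapsto\zeta$ is close to the identity in $C^1$. Since $\big|\pa_\rho|\zeta|\big|\le C(\rho^{-3/2}+|F|)$, (a) follows.

For (b) put $d=\zeta-\widetilde\zeta$. Subtracting the equations gives
\begin{align*}
\pa_\rho|d|&\le C\big(\rho^{-1}|I-\widetilde I|+\rho^{-3/2}|d|+|F-\widetilde F|\big),\\
\pa_\rho|I-\widetilde I|&\le C\big(\rho^{-3/2}|d|+|F-\widetilde F|\big).
\end{align*}
Hence $q=\rho^{-\delta}|d|+|I-\widetilde I|$ satisfies $\dot q\le C\rho^{-1-\delta}q+C|F-\widetilde F|$. So $q$ is bounded by the right side of \eqref{diff}.

Finally $|\dot I|\le C\rho^{-3/2}$, so $I=I_\infty+O(\rho^{-1/2})$. By \eqref{zeta} the derivative of $\zeta e^{-i\rho-i\kappa I_\infty\log\rho}$ is $O(\rho^{-3/2})$. Its limit $a$ satisfies $|a|^2=I_\infty$, which proves (c).
\end{proof}

\begin{lemma}\label{Lback}
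Let $\Psi$ solve \eqref{ode} for $r\le0$, with $\Psi\to\phi_*$ as $r\to-\infty$. Then the function $Z$ associated with $V=\rho^{1/2}(\Psi-\phi_*)$ is bounded for $\rho\ge1$.
\end{lemma}
\begin{proof}
The function $u=\Psi-\phi_*$ solves $\ddot u+\dot u/\rho+U'(\Psi)=0$. Its energy decreases and $u\to0$, so $\dot u\to0$. For large $\rho$ the quantity
\[
e=\tfrac12\dot u^2+U(\Psi)-U(\phi_*)+\frac{u\dot u}{2\rho}
\]
is comparable to $u^2+\dot u^2$, and $\dot e=-e/\rho+O(e^{3/2}/\rho+e/\rho^2)$. This gives first $e\le C\rho^{-1/2}$, and then $e\le C/\rho$.
\end{proof}

In particular $\Phi$ has the expansion \eqref{asym}.

\section{Growth of the energies}
We write $\pa=\pa_y$, $D=\rho^{-1}\pa$ and
\[
X=(V,\dot V,DV),\qquad e_k(\rho)=\|\pa^kX(\rho,\cdot)\|_{L^2(\R)}.
\]
Let $N\ge4$. We assume that $V$ and $\dot V$ are bounded, $\pa V\in H^{N+1}$ and $\pa\dot V\in H^N$, all locally uniformly in $\rho$.

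\begin{lemma}\label{Len}
For each $A$ there is $\Gamma$, depending only on $A$ and $U$, with the following property. Let $\rho_0\ge\Gamma^2$, and let $V$ solve \eqref{V} on $[\rho_0,\rho_1)$ with $|X|\le A+2$ and $|\pa X|\le\rho^\delta$. Then
\[
e_k(\rho)\le C_k\,\rho^{\Gamma+k\delta}\sum_{1\le i\le k}e_i(\rho_0),\qquad1\le k\le N .
\]
\end{lemma}
\begin{proof}
We remove the quadratic term with Shatah's normal form \cite{Sh}. For $\omega\in L^1(\R^2)$ let
\[
T_\omega(f,g)(y)=\iint\omega(z)\,f(y-z_1/\rho)\,g(y-z_2/\rho)\,dz .
\]
Then $DT_\omega=T_{(\pa_1+\pa_2)\omega}$ and $\rho\,\pa_\rho T_\omega=T_{\operatorname{div}(z\omega)}$. Let $\omega_0$ have Fourier transform $1/P$, where $P=3+4(\xi_1^2+\xi_1\xi_2+\xi_2^2)$. Up to a linear change of variables, $\omega_0$ is the Bessel kernel of the plane. So $\omega_0$ and $\operatorname{div}(z\omega_0)$ belong to $W^{1,1}$. With $T=T_{\omega_0}$ put
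\begin{align*}
B&=T(V,V)+2T(DV,DV)+2T(\dot V,\dot V),\\
B^\sharp&=-2T(V,\dot V)+4D\,T(DV,\dot V).
\end{align*}
Let a prime denote the derivative computed with $\rho$ frozen in $T$ and $D$, and with $\ddot V$ replaced by $(D^2-1)V$. Then
\[
B'=B^\sharp,\qquad (B^\sharp)'=(D^2-1)B+V^2 .
\]
Both identities are checked on the symbols. With $s=\xi_1+\xi_2$, the $V,V$ part of the second one is
\[
(1+2\xi_1s)(1+\xi_2^2)+(1+2\xi_2s)(1+\xi_1^2)+(1+s^2)(1-2\xi_1\xi_2)=P .
\]
It follows that $W=V-\alpha\rho^{-1/2}B$ and $W^\sharp=\dot V-\alpha\rho^{-1/2}B^\sharp$ satisfy
\[
\dot W=W^\sharp+\cR_1,\qquad\dot W^\sharp=(D^2-1)W+\cR_2,
\]
where
\begin{align*}
\cR_1&=-4\alpha\rho^{-1/2}T(\dot V,\cF)+\dots,\\
\cR_2&=\cF-\alpha\rho^{-1/2}V^2+\alpha\rho^{-1/2}\big(2T(V,\cF)-4DT(DV,\cF)\big)+\dots.
\end{align*}
The omitted terms come from the explicit dependence on $\rho$. They have the form $\rho^{-3/2}T_\omega(X_i,X_j)$, with $\omega\in W^{1,1}$ in $\cR_1$ and $\omega\in L^1$ in $\cR_2$.

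Thus each component of $\cR=(\cR_1,\cR_2,D\cR_1)$ is $\rho^{-1}$ times a finite sum of terms $g(X)$ and $T_\omega(g(X),\widetilde g(X))$. Here $\omega\in L^1$, and $g,\widetilde g$ are smooth with bounds uniform in $\rho$. The components of $\mathcal W-X$, where $\mathcal W=(W,W^\sharp,DW)$, are $\rho^{-1/2}$ times such sums.

Apply $\pa^k$ to one of these sums. The terms in which all derivatives fall on a single $X$ are bounded in $L^2$ by $\Gamma_0e_k$, with $\Gamma_0\ge1$ independent of $k$. Every other term contains $l\ge2$ differentiated factors. H\"older's inequality and the Gagliardo--Nirenberg inequality for $\pa X$ bound it by $C_k\|\pa X\|_\infty^{l-1}e_{k-l+1}$. Hence, with $E_k=\sum_{1\le i<k}\rho^{(k-i)\delta}e_i$,
\[
\rho\,\|\pa^k\cR\|_2+\rho^{1/2}\|\pa^k(\mathcal W-X)\|_2\le\Gamma_0e_k+C_kE_k .
\]
Take $\Gamma=2\Gamma_0$ and put $\widetilde e_k=\|\pa^k\mathcal W\|_2$. Since $\rho^{1/2}\ge\Gamma$, we have $e_k\le2\widetilde e_k+C_kE_k$ and $\widetilde e_k\le2e_k+C_kE_k$. The linear energy inequality gives
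\[
\pa_\rho\widetilde e_k\le\|\pa^k\cR\|_2\le\rho^{-1}\big(\Gamma\widetilde e_k+C_kE_k\big).
\]
As $E_1=0$, the lemma follows by induction on $k$.
\end{proof}

\section{The wake}
Let $\phi$ be a smooth solution of \eqref{eq} in the cone $x^\pm\ge0$. Its boundary values are $g_+(s)=\phi|_{x^+=s,\,x^-=0}$ and $g_-(s)=\phi|_{x^+=0,\,x^-=s}$. Let $\Psi$ be a solution of \eqref{ode} for $r\le0$ that is smooth up to $r=0$, regarded as a function in the cone. We assume that
\begin{equation}\label{eta}
\sum_\pm\Big(\sup|g_\pm-\Psi(0)|+\sum_{j=1}^{N+2}\|(s\pa_s)^jg_\pm\|_{L^2(ds/s)}\Big)\le\eta .
\end{equation}

\begin{lemma}\label{Lgour}
{\rm(a)} If $\eta\le1$ and $\rho\le\rho_1$, then on the hyperboloid with parameter $\rho$,
\[
\|\phi-\Psi\|_\infty+\|\rho\pa_\rho(\phi-\Psi)\|_\infty+\|\pa\phi\|_{H^{N+1}}+\|\rho\pa_\rho\pa\phi\|_{H^N}\le C(\rho_1)\,\eta .
\]

{\rm(b)} If $g_\pm$ are bounded and $g_+(s)\to\Psi(0)$ as $s\to\infty$, then $\phi-\Psi\to0$ as $x^+\to\infty$, uniformly in $\rho\le\rho_1$. The same holds with $+$ and $-$ exchanged.
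\end{lemma}
\begin{proof}
We use the integral equation
\begin{equation}\label{gour}
\phi=g_+(x^+)+g_-(x^-)-g_-(0)-x^+x^-\!\int_0^1\!\!\int_0^1U'\big(\phi(\theta x^+,\theta'x^-)\big)\,d\theta\,d\theta',
\end{equation}
which $\Psi$ satisfies with constant boundary values. The scaling in the integral commutes with $\pa=x^+\pa_+-x^-\pa_-$. It maps a hyperboloid to an earlier one by a translation in $y$.

Let $\mu(z)$ be the supremum, over the hyperboloids with $x^+x^-\le z$, of one of the following norms: $\|\phi-\Psi\|_\infty$, $\|\pa^j\phi\|_\infty$ with $1\le j\le N+1$, or $\|\pa^j\phi\|_2$ with $1\le j\le N+2$. We first restrict these norms to a square $x^\pm\le s_1$, so that $\mu$ is finite. Suppose that the derivatives of lower order have been estimated. Then \eqref{gour} gives $\mu(z)\le C\eta+C\int_0^z\mu$, and so $\mu\le C\eta$ uniformly in $s_1$. For $\rho\pa_\rho=x^+\pa_++x^-\pa_-$ we use
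\[
x^+\pa_+\phi=x^+g_+'(x^+)-x^+x^-\int_0^1U'\big(\phi(x^+,\theta x^-)\big)\,d\theta
\]
and the symmetric formula. This proves (a).

For (b) let $\mu(z)$ be the upper limit of $|\phi-\Psi|$ as $x^+\to\infty$ in the region $x^+x^-\le z$. It is finite by the argument above. In this limit $x^-\to0$, so \eqref{gour} and Fatou's lemma give $\mu(z)\le C\int_0^z\mu$. Hence $\mu=0$.
\end{proof}

\begin{proposition}\label{Pwake}
Suppose that $\Psi\to\phi_*$ as $r\to-\infty$, and let $a_0$ be its amplitude in \eqref{asym}. There are $N$, $\eta_0$ and $C$ such that \eqref{eta} with $\eta\le\eta_0$ implies
\[
|\phi-\Psi|\le C\eta\,(1+\rho)^{-1/2+\delta}.
\]
Moreover \eqref{asym} holds uniformly in $y$, with $a$ continuous and $\big||a(y)|^2-|a_0|^2\big|\le C\eta$. If $\Psi\equiv\phi_*$, the constants depend only on bounds for finitely many derivatives of $U$.
\end{proposition}
\begin{proof}
Let $A$ be the bound in Lemma \ref{Lback}. Choose $\Gamma$ and $\rho_0$ as in Lemmas \ref{Len} and \ref{Lode}, and then $N\ge20\Gamma+4$. Lemma \ref{Lgour} provides the regularity assumed in Section 3. It also shows that at $\rho=\rho_0$ we have $|Z|\le A+C\eta$, $|\pa X|\le C\eta$ and $e_k\le C\eta$ for $1\le k\le N$.

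Let $\Lambda$ be large and $\Lambda\eta\le1$. Assume that on $[\rho_0,\rho_1)$
\begin{equation}\label{boot}
|Z|\le A+1,\qquad|\pa X|\le\Lambda\eta\,\rho^\delta .
\end{equation}
Then $|DV|\le1$, and Lemma \ref{Len} gives $e_N\le C\eta\rho^{\Gamma+N\delta}$. Put $\theta=1/(N-3/2)$. For $j=1,2$, interpolation gives
\[
\|\pa^{j+1}X\|_\infty\le C\|\pa X\|_\infty^{1-j\theta}\,e_N^{j\theta}\le C\Lambda^{1-\theta}\eta\,\rho^{1/4},
\]
because $\delta+2\theta(\Gamma+(N-1)\delta)\le4\delta+1/10$. So on each ray $V$ solves \eqref{ray} with $F=\rho^{-2}\pa^2V$, and
\[
|F|+|\pa F|\le\lambda\rho^{-7/4},\qquad\lambda=C\Lambda^{1-\theta}\eta .
\]
For small $\eta$, Lemma \ref{Lode}(a) gives $|Z|\le A+1/2$. Part (b), applied to two nearby rays, gives $|\pa Z|\le C(\eta+\lambda)\rho^\delta$. Also $|\pa DV|=\rho|F|\le\lambda$. Altogether
\[
|\pa X|\le C(1+\Lambda^{1-\theta})\,\eta\rho^\delta,
\]
with $C$ independent of $\Lambda$. If we fix $\Lambda$ large and then take $\eta_0$ small, this improves \eqref{boot}. The quantities in \eqref{boot} are continuous in $\rho$, uniformly in $y$, by Lemma \ref{Lgour} and \eqref{V}. Hence \eqref{boot} holds for all $\rho\ge\rho_0$.

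Now apply parts (b) and (c) of Lemma \ref{Lode} to $V$ and $\rho^{1/2}(\Psi-\phi_*)$, and use Lemma \ref{Lgour} for $\rho\le\rho_0$. The convergence in (c) is uniform in $y$, so $a$ is continuous.
\end{proof}

\section{The wall}
Fix $n\ge2$. In this section the data on $x\ge-1$ are $(\Phi(x^2/4)+f_0,f_1)$, where $f_0,f_1$ vanish for $x\ge R$ and have $C^{n+2}$ norms at most $\ve$. For a parameter $|b|\le1/2$ we introduce coordinates by
\[
x^+=Re^\tau,\qquad r=x^+(b-x^-),\qquad\tau\ge0,\ r\ge0 .
\]
This region is determined by the data on $x\ge-1$, and its boundary $r=0$ is the light ray $x^-=b$. Equation \eqref{eq} reads
\begin{equation}\label{rind}
\phi_{\tau r}+(r\phi_r)_r=U'(\phi).
\end{equation}
Put $w=\phi-\Phi(r)$, $Y=\Phi'$ and $\|w\|^2=\int(rw_r^2+w^2)\,dr$. Integrals in $r$ are over $(0,\infty)$ unless stated otherwise. The norm is equivalent to that of $H^1(\R^2)$ on radial functions.

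Since $U''(0)>0$, $\Phi$ and its derivatives are $O(e^{-c\sqrt r})$. For $x^-\le-R/2$ we have $\phi=\Phi(r-bx^+)$, so there are no boundary terms at $r=\infty$ below. At $\tau=0$,
\begin{equation}\label{data}
\begin{gathered}
\|w+bRY\|\le C(\ve+b^2),\\
\|\pa_\tau^jw\|+\sup_r|\pa_r\pa_\tau^jw|\le C(\ve+|b|),\qquad 0\le j\le n+1 .
\end{gathered}
\end{equation}

In these coordinates $\Phi$ has one unstable mode, which corresponds to a change of $b$. We remove it by a shooting argument.

\begin{lemma}\label{Lshoot}
If $\ve$ is small, there is $b$ with $|b|\le C\ve$ such that
\[
\sup_{\tau\ge0}\|w\|^2+\int_0^\infty w_\tau(\tau,0)^2\,d\tau\le C\ve^2 .
\]
\end{lemma}
\begin{proof}
We may assume $\ve>0$. We have $w_{\tau r}=Lw+\cN$ with $|\cN|\le Cw^2$. Differentiating \eqref{ode} gives $LY=Y'$ and $L(rY)=-(rY)'$. Define
\[
\ell_+(w)=\int w\,(rY)'\,dr,\qquad\ell_-(w)=\int wY'\,dr .
\]
Then $\ell_+(Y)=-\ell_-(rY)=\frac12\int Y^2>0$. Integration by parts gives
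\begin{equation}\label{ell}
\pa_\tau\ell_+=\ell_++O(\|w\|^2),\qquad
\pa_\tau\ell_-=-\ell_--Y(0)w_\tau(\tau,0)+O(\|w\|^2).
\end{equation}

Let $Q$ be the quadratic form of $L$. Then $Q(rY)=0$, and $\ker\ell_+$ is the $Q$-orthogonal complement of $rY$. By (H2) there is no two dimensional space on which $Q\le0$. Hence $Q\ge0$ on $\ker\ell_+$, with equality only for multiples of $rY$. It follows that
\begin{equation}\label{coerc}
Q(w)\ge-C|\ell_+|\,\|w\|,\qquad
c\|w\|^2\le Q(w)+C(\ell_+^2+\ell_-^2).
\end{equation}
The second inequality is obtained by weak compactness, since $\ell_-(rY)\ne0$ and $U''(\Phi)\to U''(0)>0$.

Multiplying \eqref{rind} by $\phi_\tau$ we find
\[
\pa_\tau\int\Big(\frac r2\phi_r^2+U(\phi)\Big)dr=-\frac12\phi_\tau(\tau,0)^2 .
\]
Let $M$ be the supremum of $\|w\|$ on $[0,\tau_1]$ and put $J(\tau)=\int_0^\tau w_\tau(\cdot,0)^2$. Expanding the energy at $\Phi$ gives, for $\tau\le\tau_1$,
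\[
Q(w(\tau))+J(\tau)=Q(w(0))+O(M^3).
\]

Let $|b|\le K\ve$ and $\sigma=\frac12RK\ve\,\ell_+(Y)$. We fix $K$ so large that, by \eqref{data} and for small $\ve$, we have $\pm\ell_+(w(0))>\sigma$ when $b=\mp K\ve$. For all these $b$ we have $\|w(0)\|\le C\sigma$. Suppose that $|\ell_+|\le\sigma$ on $[0,\tau_1]$. Then \eqref{coerc} and \eqref{ell} give
\[
J\le C(\sigma^2+\sigma M+M^3),\qquad|\ell_-|\le C(\sigma+J^{1/2}+M^2),
\]
and therefore $M^2\le C(\sigma^2+\sigma M+M^3+M^4)$. By continuity,
\begin{equation}\label{trap}
M^2+J\le C\sigma^2 .
\end{equation}

Let $\mathcal O_\pm$ be the set of $b\in[-K\ve,K\ve]$ for which there is $\tau$ with $\pm\ell_+(\tau)>\sigma$ and $\pm\ell_+>-\sigma$ on $[0,\tau]$. These sets are disjoint, relatively open and nonempty, so some $b$ lies in neither. For this $b$, suppose that $|\ell_+|$ reaches $\sigma$. At the first such time, \eqref{ell} and \eqref{trap} give $\pa_\tau|\ell_+|\ge\sigma-C\sigma^2>0$. This would put $b$ in $\mathcal O_+$ or $\mathcal O_-$. Hence $|\ell_+|<\sigma$, and \eqref{trap} holds for all times.
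\end{proof}

We fix this $b$ and write $v_j=\pa_\tau^jw$.

\begin{lemma}\label{Lflux}
If $\ve$ is small, then $|w|\le C\ve$ and
\[
\sum_{j=1}^{n+1}\int_0^\infty v_j(\tau,0)^2\,d\tau\le C\ve^2,\qquad
\lim_{\tau\to\infty}\,\sup_{r\ge0}|w(\tau,r)|=0 .
\]
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{vj}
\pa_\tau\pa_rv_j+\pa_r(r\pa_rv_j)=G_j,
\end{equation}
where $G_0=U'(\phi)-U'(\Phi)$ and $G_j=U''(\phi)v_j+H_j$ for $j\ge1$. Each term of $H_j$ is a derivative of $U$ at $\phi$, times at least two factors $v_i$ with $1\le i<j$. We set $H_0=0$. We work on $[0,\tau_1]$ and put
\[
p_j=\|v_j(\cdot,0)\|_{L^2_\tau},\qquad
M=\ve+\sum_{j=1}^n\Big(\sup_\tau\|v_j\|+\|v_j\|_{L^2_{\tau,r}}+p_{j+1}\Big).
\]
Assuming that $M$ is small, we prove $M^2\le C(\ve^2+M^3)$. Choose $r_1$ such that $U''(\Phi)$ and $(rU''(\Phi))'$ exceed $U''(0)/2$ for $r\ge r_1$.

\emph{Step 1: bounded $r$.} Equation \eqref{vj} is a damped transport equation for $\pa_rv_j$. This is the red shift effect \cite{DR}. It gives
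\begin{equation}\label{red}
\pa_rv_j(\tau,r)=e^{-\tau}\pa_rv_j(0,re^{-\tau})+\int_0^\tau e^{-s}G_j(\tau-s,re^{-s})\,ds .
\end{equation}
Let $r_0=1/(2\sup|U''|)$. For $r\ge r_0$ we use $|v|\le Cr^{-1/4}\|v\|$. For $r\le r_0$ we integrate \eqref{red} from $r_0$ and absorb the term that is linear in $v_j$. By induction on $j$,
\begin{equation}\label{sup}
|w|\le C\ve,\qquad|v_j|\le CM,\quad 1\le j\le n .
\end{equation}
Hence $|G_j|\le C\sum_{1\le i\le j}|v_i|$ for $1\le j\le n+1$. Next we integrate \eqref{red} from $r=0$, take the norm in $L^2_\tau$ and apply Gronwall's lemma in $r$. This gives
\begin{equation}\label{loc}
m_j:=\sup_{r\le r_1}\|v_j(\cdot,r)\|_{L^2_\tau}\le C\Big(\ve+\sum_{1\le i\le j}p_i\Big),\qquad1\le j\le n+1 .
\end{equation}

\emph{Step 2: a weighted bound.} Let $0\le j\le n-1$ and $v=v_j$. Multiplying \eqref{vj} by $rv$ gives
\[
\int r^2v_r^2+\int rvG_j=\int rv\,(v_{\tau r}-v_r).
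\]
For $r\ge r_1$ we have $vG_j\ge cv^2-|vH_j|$. Therefore
\[
\|\sqrt r\,v_j\|_2\le C\big(\|v_j\|+\|v_{j+1}\|+\|\sqrt rH_j\|_2\big).
\]
By induction $\|\sqrt r\,G_j\|_2\le CM$. Since $(rv_r)^2\le2\int|rv_r|\,|G_j-v_{\tau r}|$, we conclude that
\begin{equation}\label{rvr}
|r\pa_rv_j|\le CM,\qquad0\le j\le n-1 .
\end{equation}
Together with \eqref{sup} this shows that $(rU''(\phi))_r=(rU''(\Phi))'+O(M)$ and
\[
|H_j|+|\pa_\tau H_j|+|r\pa_rH_j|\le CM\sum_{1\le i\le j}|v_i|,\qquad1\le j\le n .
\]

\emph{Step 3: two multipliers.} Let $1\le j\le n$, $v=v_j$ and $H=H_j$. The multipliers $2rv_r$ and $2v_\tau$ give
\begin{gather*}
\pa_\tau\int rv_r^2+\int(rU''(\phi))_r\,v^2=-2\int(rH)_r\,v,\\
\pa_\tau\int\big(rv_r^2+U''(\phi)v^2+2Hv\big)+v_\tau(\tau,0)^2=\int\big(U'''(\phi)v_1v^2+2H_\tau v\big).
\end{gather*}
The integrals in $\tau$ of the right sides are $O(M^3)$, and so is $\int Hv$. The first identity thus gives
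\[
\|v_j\|_{L^2_{\tau,r}}^2\le C(\ve^2+m_j^2+M^3).
\]
In the second one we use $\int_0^{r_1}v_j^2\,dr\le C\ve^2+2r_1m_jm_{j+1}$, and get
\[
\sup_\tau\|v_j\|^2+p_{j+1}^2\le C(\ve^2+m_jm_{j+1}+M^3).
\]
Insert \eqref{loc} and absorb $p_{j+1}$. Both left sides are then at most $C(\ve^2+\sum_{i\le j}p_i^2+M^3)$. Lemma \ref{Lshoot} gives $p_1\le C\ve$, so by induction $M^2\le C(\ve^2+M^3)$. By continuity in $\tau_1$, $M\le C\ve$ for all times.

\emph{Step 4: convergence.} Since $v_1$ and $v_2$ are square integrable, both on $r=0$ and in $(\tau,r)$, we have $v_1(\tau,0)\to0$ and $\|v_1(\tau,\cdot)\|_2\to0$. By \eqref{red}, $w_r$ is bounded, and also $|w|\le C\ve r^{-1/4}$. So the functions $w(\tau,\cdot)$ are precompact in the uniform norm.

Let $w_\infty$ be a limit as $\tau\to\infty$, so that $\|w_\infty\|\le C\ve$. Test $\pa_rv_1=Lw+\cN$ against $C_0^\infty[0,\infty)$. The left side tends to zero, so $Lw_\infty+\cN(w_\infty)=0$ in $H^{-1}(\R^2)$. Since $L$ is invertible, $\|w_\infty\|\le C\|w_\infty\|^2$, and hence $w_\infty=0$.
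\end{proof}

\section{The asymptotic stability}
\begin{proof}[Proof of Theorem \ref{T1}]
Take $N$ from Proposition \ref{Pwake} with $\Psi=\Phi$, and put $n=N+1$, $m=n+2$. Section 5 gives a light ray $x^-=b$ for the right wall. By reflection it gives a light ray $x^+=b'$ for the left wall. Let $(t_0,x_0)=(b+b',b'-b)$ be their intersection.

In the region of Section 5 we have $\widetilde\Phi=\Phi(r(1-b'/x^+))=\Phi(r)+O(\ve/x^+)$. So Lemma \ref{Lflux} shows that $\phi-\widetilde\Phi$ is $O(\ve)$ there and tends to zero uniformly as $t\to\infty$. The same holds on the left.

Next we check \eqref{eta} for the cone with vertex $(t_0,x_0)$. On its right boundary, with $s=x^+-b'$, we have $s\pa_s=(1-b'/x^+)\pa_\tau$. So Lemma \ref{Lflux} bounds the part $x^+\ge R$. On the remaining bounded part, $g_+-\Phi(0)=O(\ve)$ in $C^{N+2}$. The left boundary is the same. Thus \eqref{eta} holds with $\eta=C\ve$.

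Proposition \ref{Pwake} now gives \eqref{asym} and $|\phi-\widetilde\Phi|\le C\ve(1+\rho)^{-1/2+\delta}$ in the cone. Since $g_\pm\to\Phi(0)$, Lemma \ref{Lgour}(b) gives the convergence where $\rho$ is bounded. The part of $t\ge0$ not yet covered is bounded, and there $\phi-\widetilde\Phi=O(\ve)$.
\end{proof}

\begin{lemma}\label{check}
For $0<h<2/(3\sqrt3)$, equation \eqref{phi4} can be normalized so that {\rm(H1)--(H3)} hold. Moreover $\Phi(0)-\phi_*\to0$ as $h\to0$.
\end{lemma}
\begin{proof}
Let $-c$, with $1/\sqrt3<c<1$, be the vacuum of higher energy. Put $\varphi=-c+3c\phi$ and rescale $(t,x)$ by $3c$. This gives \eqref{eq} with
\[
U'(\phi)=\mu\phi-\phi^2+\phi^3,\qquad\mu=\frac{3c^2-1}{9c^2}\in(0,2/9).
\]
We use two known facts about $\Delta u=U'(u)$ in $\R^2$, for $\mu$ in this range.

By \cite{LR} there is exactly one positive solution $\Phi$ that tends to zero at infinity, up to translations. It is radial, and the kernel of $-\Delta+U''(\Phi)$ is spanned by its two partial derivatives. In particular the radial kernel is trivial.

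By \cite{BGK} this positive solution minimizes $\int|\nabla u|^2$ among the nonzero $u\in H^1(\R^2)$ with $\int U(|u|)=0$. So $Q\ge0$ on the hyperplane $\int U'(\Phi)w=0$, and $L$ has at most one negative eigenvalue. It has one, because $Q(Y)=-\frac12Y(0)^2$ and $Y(0)=U'(\Phi(0))\ne0$.

The equation $\Phi(r)=\Phi(0)+\int_0^r\int_0^1U'(\Phi(\theta s))\,d\theta\,ds$ extends $\Phi$ smoothly to $r<0$. We have
\[
U(\Phi(0))=-\int_0^\infty (rY)'\,Y\,dr=-\frac12\int_0^\infty Y^2\,dr<0 .
\]
The set $\{U<0\}$ is a bounded interval. It contains only one critical point $\phi_*$, which is a nondegenerate minimum. For $r<0$ the energy $\frac12\dot\Phi^2+U(\Phi)$ decreases at the rate $\dot\Phi^2/\rho$, so $\Phi$ stays in this interval. If the energy had a limit greater than $U(\phi_*)$, then $\Phi$ would follow a periodic orbit of the undamped equation more and more closely, and $\int\dot\Phi^2\,d\rho/\rho$ would diverge. Hence $\Phi\to\phi_*$. A further rescaling makes $U''(\phi_*)=1$. As $h\to0$ we have $\mu\to2/9$, and the interval shrinks to a point.
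\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We use Proposition \ref{Pwake} with $\Psi\equiv\phi_*$. Its constants $N$ and $\eta_0$ can be chosen uniformly for small $h$. Take $n$, $m$ as before and $b$ from Section 5. We place the vertex at $x^+=-1$, $x^-=b$. For $t\ge0$ and $x^+\le-1$ we have $\phi=\phi_*$.

Suppose first that $\ve=0$, so that $b=0$. Then $\phi=\Phi(0)$ on the right boundary for $x^+\ge-1/2$, and $\phi=\phi_*$ on the left boundary for $x^-\ge1$. The rest of the boundary is determined by the data on $[-2,0]$. By the integral equation for $\Phi$, these data differ from $\phi_*$ by at most $C_0|\Phi(0)-\phi_*|$ in $C^m$. Here and below $C_0$ is independent of $h$ and $R$.

For small $\ve$, continuous dependence and Lemma \ref{Lflux} therefore give \eqref{eta} with
\[
\eta=C_0|\Phi(0)-\phi_*|+C\ve .
\]
By Lemma \ref{check} this is less than $\eta_0$ if $h_0$, and then $\ve_0$, are small. So \eqref{asym} holds.

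In the cone, both $\phi$ and $\widetilde\Phi$ are within $C\rho^{-1/2}$ of $\phi_*$. Where $\rho$ is bounded we apply Lemma \ref{Lgour}(b), with $\Psi=\Phi$ on the right and $\Psi\equiv\phi_*$ on the left. For $x^-\le b$ the convergence follows from Lemma \ref{Lflux}, as in the proof of Theorem \ref{T1}.
\end{proof}

\begin{thebibliography}{KMMV}
\bibitem[BV]{BV} V. Banica and L. Vega, Scattering for 1D cubic NLS and singular vortex dynamics, J. Eur. Math. Soc. 14 (2012).
\bibitem[BGK]{BGK} H. Berestycki, T. Gallou\"et and O. Kavian, \'Equations de champs scalaires euclidiens non lin\'eaires dans le plan, C. R. Acad. Sci. Paris 297 (1983).
\bibitem[CN]{CN} T. Cazenave and I. Naumkin, Modified scattering for the critical nonlinear Schr\"odinger equation, J. Funct. Anal. 274 (2018).
\bibitem[CLY]{CLY} G. Chen, Y. Li and Z. Yang, Asymptotic stability of moving kinks with an internal mode, arXiv:2611.13279.
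\bibitem[CL]{CL} G. Chen and J. L\"uhrmann, Asymptotic stability of the sine-Gordon kink, arXiv:2411.07004.
\bibitem[C]{C} S. Coleman, Fate of the false vacuum: semiclassical theory, Phys. Rev. D 15 (1977).
\bibitem[DR]{DR} M. Dafermos and I. Rodnianski, The red-shift effect and radiation decay on black hole spacetimes, Comm. Pure Appl. Math. 62 (2009).
\bibitem[D]{D} J.-M. Delort, Existence globale et comportement asymptotique pour l'\'equation de Klein--Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1, Ann. Sci. \'Ecole Norm. Sup. 34 (2001); erratum, 39 (2006).
\bibitem[DM]{DM} J.-M. Delort and N. Masmoudi, Long-time dispersive estimates for perturbations of a kink solution of one-dimensional cubic wave equations, Mem. Eur. Math. Soc. (2022).
\bibitem[FTBK]{FTBK} M. B. Fogel, S. E. Trullinger, A. R. Bishop and J. A. Krumhansl, Dynamics of sine-Gordon solitons in the presence of perturbations, Phys. Rev. B 15 (1977).
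\bibitem[GJ]{GJ} B. Galv\~ao-Sousa and R. L. Jerrard, Accelerating fronts in semilinear wave equations, Rend. Circ. Mat. Palermo 64 (2015).
\bibitem[GV]{GV} J. Garriga and A. Vilenkin, Perturbations on domain walls and strings: a covariant theory, Phys. Rev. D 44 (1991).
\bibitem[KMM]{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, J. Amer. Math. Soc. 30 (2017).
\bibitem[KMMV]{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz and H. Van Den Bosch, A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models, Ann. PDE 7 (2021).
\bibitem[LR]{LR} M. Lewin and S. Rota Nodari, The double-power nonlinear Schr\"odinger equation and its generalizations: uniqueness, non-degeneracy and applications, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem[LS]{LS} H. Lindblad and A. Soffer, A remark on asymptotic completeness for the critical nonlinear Klein--Gordon equation, Lett. Math. Phys. 73 (2005).
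\bibitem[RS]{RS} I. Rodnianski and J. Speck, On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data, J. Eur. Math. Soc. 24 (2022).
\bibitem[Sh]{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem[St]{St} D. M. A. Stuart, Perturbation theory for kinks, Comm. Math. Phys. 149 (1992).
\bibitem[W]{W} W. W.-Y. Wong, Stability and instability of expanding solutions to the Lorentzian constant-positive-mean-curvature flow, preprint (2014).
\end{thebibliography}
\end{document}
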